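\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{cleveref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\df}{\textbf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}

\title[Topological symmetrization]{Topological symmetrization \\
for finitely dependent tiling and colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Z^d$ has an isometry-invariant finitely dependent perfect
matching, and a translation-invariant finitely dependent edge colouring with
$2d$ colours, if and only if $d\geq 3$.  Neither problem can be solved by a
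local algorithm in any dimension.  More generally we determine, for all
$d\geq2$, which finite sets of boxes admit a finitely dependent tiling: the only
obstructions are two-dimensional.  We also obtain a finitely dependent
$4$-colouring of $\Z^d$ that is invariant under all isometries and all
permutations of the colours.  The constructions come from a single principle.
Whenever a finite group acts on a simply connected space, there is a slowly
varying finitely dependent field with values in that space whose law is
invariant under the group.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Our subject is the range of local constraints that a finitely dependent process
can satisfy.  Distances in $\Z^d$ are measured in the $1$-norm $|\cdot|$.  Call
a process $X=(X(v):v\in\Z^d)$ \df{$k$-dependent} if its restrictions to any two
sets at distance more than $k$ are independent, and \df{finitely dependent} if
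this holds for some $k$.  Invariance under a group always means invariance in
law.

A \df{box} is a product of $d$ finite intervals of $\Z$, whose cardinalities are
its \df{sides}.  A \df{tiling} by a finite set $\B$ of boxes is a partition of
$\Z^d$ into translates of members of $\B$.  A \df{perfect matching} is a tiling
by the $d$ dominoes.  We regard a random partition as the process that records
at $v$ the part containing $v$, as seen from $v$.  Likewise a random edge
colouring records at $v$ the colours of the $2d$ incident edges.

Holroyd and Liggett \cite{hl} discovered that translation-invariant finitely
dependent proper colourings exist.  Holroyd \cite{sym} constructed an
isometry-invariant one on every $\Z^d$, using four colours; three are too few
when $d\geq2$ \cite{hsw}.  Tim\'ar \cite{timar} and Akbari et al.\ \cite{akbari}
extended existence to graphs of bounded degree, and the latter showed that every
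locally checkable problem with an $O(\log^*n)$-round distributed algorithm has a
finitely dependent solution.  Chandgotia and Thorat \cite{ct} treated subshifts
with strong mixing properties, and found cohomological obstructions for others.

The higher-dimensional constructions just mentioned follow a common plan.  A
finitely dependent colouring is used to break symmetry, and a local algorithm
does the rest.  This plan cannot produce a perfect matching, because the
algorithm would also run on a large torus with an odd number of sites.  For the
same reason, local algorithms need $2d+1$ colours to colour the edges of $\Z^d$
\cite{grids,gww}.  We show that finite dependence overcomes this parity
obstruction from dimension three onwards.

\begin{thm}\label{match}
For $d\geq1$ the following are equivalent.
\begin{enumerate}[label={\rm(\roman*)}]
\item $d\geq 3$.
\item $\Z^d$ has a translation-invariant finitely dependent perfect matching.
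\item $\Z^d$ has an isometry-invariant finitely dependent perfect matching.
\item $\Z^d$ has a translation-invariant finitely dependent proper edge
colouring with $2d$ colours.
\end{enumerate}
\end{thm}

The statement about matchings is one case of a complete classification of
tilings by boxes.  Write $b_1,\ldots,b_d$ for the sides of a box $b$.

\begin{thm}\label{boxes}
Let $d\geq2$ and let $\B$ be a finite set of boxes.  There exists a
translation-invariant finitely dependent tiling of $\Z^d$ by $\B$ if and only if
\begin{equation}\label{cond}
\begin{gathered}
\text{for all directions $i\neq j$ and all primes $p,q$ (possibly equal),}\\
\text{some $b\in\B$ has $p\nmid b_i$ and $q\nmid b_j$.}
\end{gathered}
\end{equation}
If in addition $\B$ is closed under permutations of the coordinates, then the
tiling can be taken isometry-invariant.
\end{thm}

For example, a single box, allowed in all orientations, has a finitely dependent
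tiling precisely when no prime divides $d-1$ of its sides.  In $\Z^3$ this
includes the bars $1\times1\times n$ and the brick $2\times3\times5$, but not
the slab $1\times2\times2$.  By contrast, no box of volume greater than $1$ can
be laid by a local algorithm, as a torus of side coprime to its volume shows.

The tiling problem for local rules was raised by Gao, Jackson, Krohne and Seward
\cite{gjks}.  The classification of finitely dependent box tilings for $d=2$ is
due to Chandgotia and Thorat \cite{ct}.  Necessity of \eqref{cond} in any
dimension reduces to the planar case, and we include a proof for completeness.
What is new in Theorems \ref{match} and \ref{boxes} is existence for $d\geq3$:
there are no obstructions other than those visible in a coordinate plane.

The same method strengthens the existence theorem of \cite{sym}.  Applying one
random permutation to the colours of a finitely dependent colouring makes it
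symmetric in the colours, but in general destroys finite dependence.
Nevertheless the two properties are compatible, even with the optimal number of
colours.

\begin{thm}\label{colour}
For every $d\geq1$ there is a finitely dependent proper $4$-colouring of $\Z^d$
that is invariant under all isometries and all permutations of the colours.

More generally, let $\Lambda$ be a subgroup of $\Z^d$ of finite index $q$, and
let $S\subset\Z^d\setminus\Lambda$ be finite.  There is a finitely dependent
process $X$ with values in $\{1,\ldots,q+2\}$ such that $X(u)\neq X(v)$ whenever
$u-v\in S$, and which is invariant under all permutations of the colours and all
isometries that permute the cosets of $\Lambda$.
\end{thm}

Thus $(m+1)^d+2$ colours suffice to distinguish all pairs of sites within
$\infty$-distance $m$, whereas even a deterministic colouring needs $(m+1)^d$.

All our constructions rest on the following symmetrization principle.  Simply
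connected spaces are understood to be non-empty and path-connected.

\begin{thm}\label{main}
Let a finite group $G$ act by homeomorphisms on a simply connected metric space
$Y$.  For any $d\geq1$ and $\epsilon>0$ there is an isometry-invariant finitely
dependent process $\Phi=(\Phi(v):v\in\Z^d)$, taking finitely many values in $Y$,
such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\dist(\Phi(u),\Phi(v))\leq\epsilon$ almost surely for all neighbours
$u,v$;
\item $(g\Phi(v):v\in\Z^d)$ has the same law as $\Phi$, for every $g\in G$.
\end{enumerate}
\end{thm}

The statement has content when $G$ has no fixed point.  A constant field whose
value is uniform on an orbit then has every property except finite dependence.
Simple connectivity cannot be dropped: if the conclusion held for the circle,
the proof of Theorem \ref{colour} would give a finitely dependent $3$-colouring
of $\Z^2$, contradicting \cite{hsw}.  We obtain no useful bound on the
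dependence distance in any of these theorems.

\subsection*{Finitary factors}
Every translation-invariant finitely dependent process on $\Z^d$ is a finitary
factor of an i.i.d.\ process \cite{spinka}, and the colourings of \cite{sym}
have codings whose radius has exponential tail.  No such coding is possible in
Theorem \ref{match}.  Indeed, if a perfect matching is a finitary factor with
coding radius $R$, then $\P(R>n/2-2)\geq n^{-d}$ for all large odd $n$.
Otherwise, with positive probability, the factor could be evaluated at every
site of the torus $(\Z/n\Z)^d$, and it would match an odd number of sites.  So
the matchings constructed here are finitely dependent, and yet all their
finitary codings have $\E R^d=\infty$.

\section{Preliminaries and proof outline}
\label{prelim}

A \df{range-$m$ colouring} assigns to each site one of finitely many colours
$1,2,\ldots$, in such a way that distinct sites within distance $m$ receive
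different colours.  An \df{$m$-net} is a set of sites whose elements are more
than $m$ apart, and which comes within distance $m$ of every site.  The real
balls of radius $m/2$ around its elements are disjoint, so comparing volumes
shows that
\begin{equation}\label{count}
\text{an $m$-net has at most $(2r+1)^d$ points within distance $rm$ of any site.}
\end{equation}
The only earlier result on finite dependence that our constructions need is the
following.

\begin{lemma}[\cite{sym}]\label{nets}
For all $d,m\geq1$ there exist an isometry-invariant finitely dependent
range-$m$ colouring and an isometry-invariant finitely dependent $m$-net of
$\Z^d$.
\end{lemma}

The colouring is step (vi) in Section 2 of \cite{sym}.  The net is obtained from
it by going through the colours in order, accepting each site that has no
accepted site within distance $m$.

Say that a map between configurations has \df{finite range} if its output at
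each site is determined by its input within a fixed distance of that site.  We
do not require it to commute with translations.  We will use Theorem \ref{main}
in the following way.

\begin{lemma}\label{twist}
Let $G$, $Y$ and $\Phi$ be as in Theorem \ref{main}, and let $Z$ be an
independent isometry-invariant finitely dependent process.  Let a group $\Gamma$
of isometries of $\Z^d$ act on $Y$ through a homomorphism to $G$, and let it act
on $\Phi$ by
\[
(\theta\Phi)(v):=\theta\cdot\Phi(\theta^{-1}v).
\]
If $F$ has finite range and commutes with $\Gamma$, then $F(\Phi,Z)$ is finitely
dependent and $\Gamma$-invariant.
\end{lemma}

\begin{proof}
The pair $(\Phi,Z)$ is finitely dependent, and finite-range maps preserve this
property.  The law of $\Phi$ is invariant under isometries of the sites and,
separately, under $G$.  Hence it is invariant under the combined action above.
\end{proof}

Finite dependence and invariance are also preserved when we make independent
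uniform choices from equivariantly and locally defined finite sets, one for each
site, or one for each part of a partition into bounded parts.

To explain the role of topology, consider perfect matchings of $\Z^3$.  It is
enough to partition $\Z^3$ into bounded boxes each having an even side.  Cutting
along every second plane in each direction achieves this, but it involves a
global choice of three parities.  We let the parities vary from place to place
instead.  Describe a local choice by a point of $[0,1]^3$, whose $i$th
coordinate is $0$ or $1$ if the parity in direction $i$ is settled, and lies in
between if it is in transition.  We need at least one parity to be settled
everywhere, so the permitted points form the surface of the cube.  A unit
translation acts on this surface by a reflection.  The surface of the cube is
simply connected, while the boundary of the square is not, and this is the
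difference between $d=3$ and $d=2$.

\subsection*{Steps of the construction}
We will build the following objects in turn.
\begin{enumerate}[label=(\roman*)]
\item A $G$-invariant exchangeable random map from a skeleton of the infinite
simplex to $Y$, with independent restrictions to disjoint faces
(Section \ref{simplex}).
\item The field $\Phi$, by composing this map with a partition of unity
attached to a net.  The colourings follow at once (Section \ref{lattice}).
\item A partition of $\Z^d$ into large boxes, each having all but two of its
sides divisible by a prescribed integer (Section \ref{conc}).
\item Tilings and edge colourings, by treating each large box separately
(Section \ref{conc}).
\end{enumerate}
The main step is (i).  We extend the map one dimension at a time, as in
classical obstruction theory.  At each stage the obstruction cocycle must be
written as a coboundary, by a method that respects the symmetries and creates no
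dependence between disjoint faces.  Averaging does this over the reals.  To
round the result to integers we use a Haar-random cochain with prescribed
coboundary, which is what lattice gauge theory would call a field with given
curvature in a random gauge.  Such a cochain has the required independence
provided its degree is at least $1$.  Simple connectivity ensures that degree
$0$ never arises.

The planar obstruction is proved in Section \ref{plane}.

\section{Symmetrization}
\label{simplex}

Fix a finite group $G$ and a countably infinite set $V$.  A \df{$j$-simplex} is
a subset of $V$ of size $j+1$, where $j\geq0$, and an \df{ordered $j$-simplex}
is a tuple $t=(t_0,\ldots,t_j)$ of distinct elements of $V$.  For $S\subseteq V$
let $\Delta^k(S)$ be the set of probability vectors on $S$ with at most $k+1$
non-zero entries.  Let $\iota_t$ be the affine map from the standard
$j$-dimensional simplex that sends its $i$th vertex to the point mass at $t_i$.
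A map $f$ on $\Delta^k(V)$ is described by the family of maps $f\circ\iota_t$,
for $t$ of dimension at most $k$, and we call $f$ continuous if all of these are.

\begin{prop}\label{exch}
Let $G$ act by homeomorphisms on a simply connected space $Y$, and let $k\geq0$.
There is a random continuous map $f:\Delta^k(V)\to Y$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item almost surely, all the maps $f\circ\iota_t$ lie in a deterministic finite
set;
\item the law of $f$ is invariant under permutations of $V$ and under $G$;
\item the restrictions of $f$ to $\Delta^k(S)$ and $\Delta^k(T)$ are independent
whenever $S,T\subset V$ are disjoint.
\end{enumerate}
\end{prop}

The proof is an induction in which we keep track of auxiliary variables, and of
a stronger form of (iii).  An \df{array} is a family $D=(D(t))$ of random
variables indexed by ordered simplices, with values in a standard Borel space on
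which $G$ acts measurably.  Permutations of $V$ act on the indices.  Let $\F_S$
be the $\sigma$-algebra generated by the $D(t)$ with all entries of $t$ in $S$;
in particular $\F_\emptyset$ is trivial.  We write $\F_t$ when $S$ is the set of
entries of $t$.  Call $D$ \df{good} if
\begin{enumerate}[label=(\alph*)]
\item its law is invariant under permutations of $V$ and under $G$;
\item for all finite $S,T\subset V$, the $\sigma$-algebras $\F_S$ and $\F_T$ are
conditionally independent given $\F_{S\cap T}$.
\end{enumerate}
A second array $Z$ is \df{adapted} to $D$ if each $Z(t)$ is $\F_t$-measurable
and the pair $(D,Z)$ satisfies (a).  To \df{enlarge} $D$ is to replace it with a
good array of the form $(D,D')$.  Adapted arrays remain adapted when $D$ is
enlarged.

Note that (b) is preserved if we adjoin variables indexed by simplices that are
independent of each other and of $D$.  Indeed, those indexed by subsets of
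$S\cap T$, by the other subsets of $S$, and by the other subsets of $T$ form
three independent families.

\subsection*{Making choices}
Give each simplex $\sigma$ a uniformly random ordering $t_\sigma$ and a
uniformly random element $g_\sigma\in G$, all independent.  These \df{frames}
form a good array, in which $D(t)=g_\sigma$ if $t=t_\sigma$ and $D(t)$ is a
dummy symbol otherwise.  From now on every good array is an enlargement of this
one.

Frames allow us to make arbitrary choices without losing symmetry.  Suppose that
we wish to attach an object to each $j$-simplex $\sigma$, subject to a
satisfiable condition that involves only adapted data on $\sigma$ and is
respected by reorderings and by $G$.  Fix any measurable rule that produces such
an object on the standard simplex.  Transport the data on $\sigma$ to the
standard simplex using $t_\sigma$, apply $g_\sigma^{-1}$, use the rule, and
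transport the result back.  This procedure commutes with permutations of $V$ and
with $G$, so its output is adapted.  If the data take finitely many values then
so does the output.  All choices below are made in this way.

\subsection*{Primitives of cocycles}
A \df{$j$-cochain} with values in an abelian group is an alternating function
$A$ of ordered $j$-simplices.  Its coboundary is
$\delta A(t)=\sum_i(-1)^iA(t^{(i)})$, where $t^{(i)}$ is $t$ with its $i$th entry
deleted.  It is a \df{cocycle} if $\delta A=0$.  For $j\geq1$, every $j$-cocycle
on the simplices of a set $T\subseteq V$ is a coboundary there.

\begin{lemma}\label{haar}
Let $K$ be a compact metrizable abelian group on which $G$ acts by continuous
automorphisms, and let $j\geq1$.  Let $D$ be good and let $z$ be an adapted
$K$-valued $(j+1)$-cocycle.  Then there is a random $K$-valued $j$-cochain $A$
with $\delta A=z$ such that $(D,A)$ is good.
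\end{lemma}

\begin{proof}
Fix $w\in V$.  The solutions of $\delta A=z$ correspond bijectively to the
$(j-1)$-cochains $\xi$ on $V\setminus\{w\}$, through the formulae
\begin{equation}\label{cone}
A(w,s)=\xi(s),\qquad A(t)=z(w,t)+\delta\xi(t)\qquad(w\notin s,t).
\end{equation}
Indeed, the second formula says that $\delta A-z$ vanishes on all simplices
containing $w$, and a cocycle with this property is zero.  The solutions thus
form a coset of the compact group of $j$-cocycles.  Conditionally on $D$, let
$A$ have the Haar distribution on this coset.  This definition does not involve
$w$, and it commutes with permutations of $V$ and with $G$.  So $(D,A)$
satisfies (a).  Moreover, for every choice of $w$, the values of $\xi$ on
different simplices are independent Haar elements of $K$, independent of $D$.

Let $\F'_S$ denote the $\sigma$-algebras of $(D,A)$.  If $w\in S$, then
\eqref{cone} shows that $\F'_S$ is generated by $\F_S$ and the restriction of
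$\xi$ to $S\setminus\{w\}$.  When $S$ and $T$ intersect, we choose
$w\in S\cap T$, and (b) follows from our remark on adjoining independent
variables.

When $S$ and $T$ are disjoint and non-empty, choose $w\in S$.  Since $j\geq1$,
the restrictions of $\xi$ to $S\setminus\{w\}$ and to $T$ are independent, and
the restriction of $\delta\xi$ to $T$ is Haar distributed on the group of all
$j$-cocycles on $T$.  Hence, given $D$ and $\F'_S$, the restriction of $A$ to
$T$ is Haar distributed on the solutions of $\delta A=z$ within $T$.  This
conditional law is $\F_T$-measurable, and $\F_T$ is independent of $\F'_S$.
Therefore $\F'_T$ is independent of $\F'_S$.
\end{proof}

Obstruction cocycles take values in discrete groups, which in general have no
Haar probability measure.  The next lemma deals with this.

\begin{lemma}\label{round}
Let $G$ act by automorphisms on an abelian group $\pi$, and let $k\geq2$.  Let
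$D$ be good and let $o$ be an adapted $\pi$-valued $(k+1)$-cocycle taking
finitely many values.  Then, after enlarging $D$, there is an adapted
$\pi$-valued $k$-cochain $b$, taking finitely many values, with $\delta b=o$.
\end{lemma}

\begin{proof}
The values that $o$ takes with positive probability generate a finitely
generated $G$-invariant subgroup $P$ of $\pi$.  Its torsion subgroup $P_0$ is
finite, and $\Lambda:=P/P_0$ is a lattice in the real vector space
$W:=\Lambda\otimes\R$, on which $G$ acts linearly.  Let $\bar o$ be the image of
$o$ in $\Lambda$.

We first find a real primitive of $\bar o$.  For an ordered $k$-simplex $t$, set
\[
\beta(t):=\E\bigl[\bar o(w,t)\bigm|\F_t\bigr],\qquad w\notin t.
\]
By (a), this does not depend on $w$, and $\beta$ is an adapted $W$-valued
cochain.  It is bounded because $\bar o$ is.  Now let $s$ be an ordered
$(k+1)$-simplex and let $w\notin s$.  The cocycle identity reads
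\[
\bar o(s)=\sum_i(-1)^i\,\bar o(w,s^{(i)}).
\]
Take conditional expectations given $\F_s$.  The simplices $(w,s^{(i)})$ and $s$
intersect in $s^{(i)}$, so (b) gives
$\E[\bar o(w,s^{(i)})\mid\F_s]=\beta(s^{(i)})$.  Thus $\delta\beta=\bar o$.

Next we round $\beta$.  Since $\bar o$ takes values in $\Lambda$, the image $z$
of $-\beta$ in the torus $W/\Lambda$ is a $k$-cocycle.  Apply Lemma \ref{haar}
with $j=k-1\geq1$ to enlarge $D$ by a cochain $A$ with $\delta A=z$.  Using the
frames and a bounded Borel section of $W\to W/\Lambda$, lift $A$ to a bounded
adapted $W$-valued cochain $a$.  Then
\[
b_1:=\beta+\delta a
\]
vanishes modulo $\Lambda$ and is bounded.  So it takes finitely many values, all
in $\Lambda$, and $\delta b_1=\bar o$.

It remains to treat the torsion.  Using the frames, lift $b_1$ to an adapted
$P$-valued cochain $b_2$ taking finitely many values.  Then $o-\delta b_2$ is an
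adapted cocycle with values in the finite group $P_0$.  By Lemma \ref{haar} with
$j=k$, a further enlargement provides a $P_0$-valued cochain $b_3$ with
$\delta b_3=o-\delta b_2$.  Take $b:=b_2+b_3$.
\end{proof}

We recall the facts that we need from obstruction theory; see for instance
\cite[Chapter 7]{dk}.  Let $Y$ be simply connected and let $k\geq2$.  The free
homotopy classes of maps from the $k$-sphere to $Y$ form the abelian group
$\pi_k(Y)$, and homeomorphisms of $Y$ act on it by automorphisms.  Given a
continuous $f:\Delta^k(V)\to Y$ and an ordered $(k+1)$-simplex $t$, let
$o_f(t)\in\pi_k(Y)$ be the class of $f$ on the oriented boundary of $t$.  Then
$o_f$ is a cocycle.  Altering $f$ in the interior of an oriented $k$-simplex
determines a \df{difference class} in $\pi_k(Y)$, and every class can be
realized in this way.  With a suitable sign convention, if $f'$ is obtained from
$f$ by alterations whose difference classes form the cochain $b$, then
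\begin{equation}\label{diff}
o_{f'}=o_f-\delta b.
\end{equation}

\begin{proof}[Proof of Proposition \ref{exch}]
We show by induction on $k$ that there are a good array $D$ and a continuous
$f:\Delta^k(V)\to Y$ such that the array $(f\circ\iota_t)$ is adapted and takes
finitely many values.  Properties (ii) and (iii) then follow from (a) and (b)
respectively.

For $k=0$, fix $y\in Y$ and send the vertex $v$ to $g_{\{v\}}y$.

Suppose that $D$ and $f$ are given for $k$.  We claim that $f$ can be modified
so as to be null-homotopic on the boundary of every $(k+1)$-simplex.  For
$k=0,1$ this already holds, since $Y$ is simply connected.  For $k\geq2$, the
cocycle $o_f$ is adapted and takes finitely many values.  By Lemma \ref{round},
after enlarging $D$ we have $o_f=\delta b$ for an adapted $b$ taking finitely
many values.  Using the frames, alter $f$ in the interior of each $k$-simplex
$t$, with difference class $b(t)$.  The new map is still adapted and takes
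finitely many values, and by \eqref{diff} its obstruction cocycle is zero.  This
proves the claim.

Finally, use the frames to choose an extension of $f$ over each $(k+1)$-simplex.
Only finitely many boundary maps occur, so only finitely many extensions are
used.
\end{proof}

\section{Fields and colourings}
\label{lattice}

We now transfer the random map to the lattice.  The point is that the dimension
of the skeleton that we need does not depend on the scale of the net.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be given by Proposition \ref{exch} with $V=\Z^d$ and $k=7^d-1$.  Let
$\N$ be an independent $m$-net from Lemma \ref{nets}, where $m$ will be large.
For sites $u,v$ put
\[
h_v(u):=\mathbf 1[u\in\N]\,\max\bigl(0,\,2m-|u-v|\bigr),
\qquad \mu_v:=h_v/\|h_v\|_1 .
\]
Note that $\|h_v\|_1\geq m$.  If $v$ and $v'$ are neighbours, then $h_v$ and
$h_{v'}$ are both supported on the net points within distance $3m$ of $v$.  By
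\eqref{count} there are at most $7^d$ of these.  So $\mu_v$ and $\mu_{v'}$ lie
in a common simplex of $\Delta^k(V)$, and
\[
\|\mu_v-\mu_{v'}\|_1\leq\frac{2\|h_v-h_{v'}\|_1}{\|h_v\|_1}\leq\frac{2\cdot7^d}{m}.
\]

Define $\Phi(v):=f(\mu_v)$.  The maps $f\circ\iota_t$ belong to a finite set of
uniformly continuous maps, and this set does not depend on $m$.  Hence (i) holds
when $m$ is large enough, and $\Phi$ takes finitely many values.  Property (ii)
is inherited from $f$.  An isometry of $\Z^d$ preserves the law of $\N$ and acts
on $V$ as a permutation, which preserves the law of $f$; so $\Phi$ is
isometry-invariant.

Lastly, let $B_v$ be the ball of radius $2m$ around $v$.  The value $\Phi(v)$ is
determined by $\N\cap B_v$ and the restriction of $f$ to $\Delta^k(B_v)$.  Since
$\N$ is finitely dependent and independent of $f$, Proposition \ref{exch}(iii)
shows that $\Phi$ is finitely dependent.
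\end{proof}

\begin{proof}[Proof of Theorem \ref{colour}]
The first statement is the case of the second in which $\Lambda$ is the even
sublattice and $S$ is the set of unit vectors.

Let $Y$ be the set of non-negative matrices, with rows indexed by the $q$ cosets
of $\Lambda$ and columns by the $q+2$ colours, in which each row sums to $1$ and
each column has at most one positive entry.  Give $Y$ the $1$-norm metric.  This
space is Lov\'asz's complex $\mathrm{Hom}(K_q,K_{q+2})$.  It is a $2$-sphere when
$q=2$.  In general $\mathrm{Hom}(K_q,K_n)$ is homotopy equivalent to a wedge of
spheres of dimension $n-q$ \cite{bk}, so $Y$ is simply connected.  Let
$G=S_q\times S_{q+2}$ permute the rows and the columns.

Take $\Phi$ from Theorem \ref{main}, with $\epsilon$ so small that
$\dist(\Phi(u),\Phi(v))<1/(q+2)$ whenever $u-v\in S$.  Let $X(v)$ be the column
of a largest entry in row $v+\Lambda$ of $\Phi(v)$, with ties broken uniformly
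and independently.  This entry is at least $1/(q+2)$.  If $u-v\in S$ and
$X(u)=X(v)=c$, then column $c$ of $\Phi(u)$ is positive in both of the distinct
rows $u+\Lambda$ and $v+\Lambda$, which is impossible.  Finite dependence and
invariance under the stated isometries follow from Lemma \ref{twist}.
Invariance under permutations of the colours follows from that of $\Phi$ under
$S_{q+2}$.
\end{proof}

\section{Matchings and tilings}
\label{conc}

The next result contains all the probability needed for tilings.  The device of
keeping nearby parallel faces apart comes from the orthogonal markers of Gao and
Jackson \cite{gj}.  The new feature is the divisibility of the sides.

\begin{prop}\label{partition}
Fix $d,N,L\geq1$.  There is an isometry-invariant finitely dependent partition
of $\Z^d$ into boxes of bounded size, such that in each box all sides are at
least $L$, and all but at most two are divisible by $N$.
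\end{prop}

\begin{proof}
A \df{wall} of direction $i$ is a hyperplane $\{x\in\R^d:x_i=a+\frac12\}$ with
$a\in\Z$.  Two walls belong to the same \df{class} if they are parallel and
their distance is a multiple of $N$.  The isometries of $\Z^d$ permute the $dN$
classes; let $G$ be the finite permutation group so obtained.

Consider assignments of non-negative weights to the classes, with total weight
$1$ in each direction.  They form a product of $d$ simplices.  Let $Y$ consist
of those assignments that are concentrated on a single class in all but at most
two directions, with the $1$-norm metric.  Then $G$ acts on $Y$.  Moreover $Y$
is a subcomplex of the product that contains its entire $2$-skeleton, because a
cell of dimension at most $2$ has at most two factors of positive dimension.
Hence $Y$ is simply connected.

Put $\kappa:=(16d+1)^d$ and $M:=N(4L\kappa+1)$.  Take $\Phi$ from
Theorem \ref{main} with $\epsilon=1/(10dM)$.  Take also an $M$-net $\N$ and a
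range-$8dM$ colouring from Lemma \ref{nets}, with all three processes
independent.  A class is \df{favoured} at $u$ if $\Phi(u)$ gives it weight more
than $1/2$.  At most one class in each direction is favoured.  By the choice of
$\epsilon$, a class of weight $1$ at $u$ is favoured at every site within
distance $4dM$ of $u$.

We treat the points of $\N$ in increasing order of colour.  Each $u\in\N$
chooses $2d$ walls, one on each side of $u$ in each direction.  In each case it
chooses the nearest wall such that
\begin{enumerate}[label=(\alph*)]
\item its distance from $u$ is between $M$ and $2M$;
\item it lies in the class favoured at $u$ in its direction, if there is one;
\item its distance is at least $L$ from every parallel wall already chosen by
another net point within distance $8dM$ of $u$.
\end{enumerate}
At least $M/N=4L\kappa+1$ walls satisfy (a) and (b).  By \eqref{count},
condition (c) excludes at most $2\kappa(2L-1)$ of them, so a choice exists.  Net
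points of equal colour are more than $8dM$ apart and do not affect one another.

Let $Q_u$ be the box enclosed by the walls of $u$.  These boxes cover $\Z^d$,
and if $Q_u$ meets $Q_{u'}$ then $|u-u'|\leq4dM$.  Assign each site to the net
point $u$ of least colour for which $Q_u$ contains it.  Now cut $Q_u$ along all
walls chosen by net points within distance $4dM$ of $u$.  Each resulting box is
either contained in or disjoint from each $Q_{u'}$, so all its sites are
assigned to the same net point.  Keep those boxes that are assigned to $u$.  As
$u$ varies, the boxes that are kept partition $\Z^d$.

Consider a box kept by $u$.  Each of its sides is the distance between two
distinct parallel walls, chosen by net points $u',u''$ within distance $4dM$ of
$u$.  This distance is at least $L$, by (c) if $u'\neq u''$ and by (a)
otherwise.  In all but at most two directions $\Phi(u)$ gives weight $1$ to some
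class.  That class is favoured at $u'$ and at $u''$, so by (b) the corresponding
side is divisible by $N$.

Since the number of colours is finite, the construction has finite range.  It
commutes with isometries, acting on $\Phi$ as in Lemma \ref{twist}.  That lemma
completes the proof.
\end{proof}

We now fill the large boxes.  The following lemma is an easy instance of the
classical theory of packing large boxes with bricks \cite{barnes}.

\begin{lemma}\label{fill}
Let $d\geq2$, suppose that $\B$ satisfies \eqref{cond}, and let $N$ be the
product of all sides of all members of $\B$.  There exists $L$ such that $\B$
tiles every box whose sides are all at least $L$, and all but at most two of
which are divisible by $N$.
\end{lemma}

\begin{proof}
Choose directions $i\neq j$ that include the exceptional ones.  Copies of any
member of $\B$ can be stacked to fill the box in the other directions.  So it
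suffices to tile every sufficiently large rectangle by the rectangles
$b_i\times b_j$ with $b\in\B$.

For a prime $p$, let $\B_p:=\{b\in\B:p\nmid b_i\}$ and
$w_p:=\prod_{b\in\B_p}b_i$.  Each $b\in\B_p$ tiles the rectangle
$w_p\times b_j$.  By \eqref{cond}, the numbers $b_j$ for $b\in\B_p$ have greatest
common divisor $1$, so every large integer is a sum of them, with repetitions.
Hence $w_p\times n$ can be tiled for all large $n$.  There are only finitely
many distinct sets $\B_p$, and the numbers $w_p$ have greatest common divisor
$1$ because $p\nmid w_p$.  So every large width is a sum of widths $w_p$, and we
place the corresponding rectangles side by side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boxes}]
Suppose that \eqref{cond} holds.  Apply Proposition \ref{partition} with the $N$
and $L$ of Lemma \ref{fill}, and give each box of the partition an independent
uniformly random tiling by $\B$.  The result is finitely dependent and
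translation-invariant.  It is isometry-invariant if $\B$ is closed under
permutations of the coordinates.

Conversely, suppose that \eqref{cond} fails for $i,j,p,q$.  A tiling by $\B$
induces a tiling of the coordinate plane spanned by directions $i$ and $j$, in
which each rectangle has width divisible by $p$ or height divisible by $q$.
Finite dependence and translation-invariance pass to this tiling, which is
impossible by Proposition \ref{obstruction} below.
\end{proof}

For edge colourings we use the following lemma, a version of which appears in
\cite{gww}.

\begin{lemma}\label{edges}
Let $Q\subset\Z^d$ be a box with all sides at least $2$ and some side even.  The
edges with an endpoint in $Q$ can be coloured with $1,1',\ldots,d,d'$ so that
the $2d$ edges at each site of $Q$ have distinct colours, and every edge leaving
$Q$ in direction $i$ has colour $i$.
\end{lemma}

\begin{proof}
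We may assume that the first side is even, and use induction on $d$.  For $d=1$,
alternate the colours $1$ and $1'$.  For $d\geq2$, write
$Q=Q_0\times\{1,\ldots,n\}$ and colour $Q_0$ by the inductive hypothesis.  The
colour $1'$ appears on no edge leaving $Q_0$.  Since $n\geq2$, there is a
sequence $c_0,\ldots,c_n$ in $\{1',d,d'\}$ with $c_0=c_n=d$ and consecutive terms
distinct.  Give colour $c_r$ to all edges between layers $r$ and $r+1$.  In
layer $r$ use the colouring of $Q_0$, with $1'$ replaced by the element of
$\{1',d,d'\}$ that differs from $c_{r-1}$ and $c_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{match}]
If $d\geq3$ then the dominoes satisfy \eqref{cond}: given $i$ and $j$, take the
domino that points in a third direction.  So (i) implies (iii), by
Theorem \ref{boxes}.

To see that (i) implies (iv), apply Proposition \ref{partition} with $N=L=2$.
Since $d\geq3$, every box has an even side.  Colour the edges at each box as in
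Lemma \ref{edges}, by a rule that depends only on its shape.  An edge that joins
two boxes receives the same colour from both.

Clearly (iii) implies (ii).  So does (iv), since each colour class is a perfect
matching.  Finally, (ii) fails for $d=2$ by Theorem \ref{boxes} with $p=q=2$.  It
fails for $d=1$ because the state of one edge determines the whole matching.
\end{proof}

\section{The planar obstruction}
\label{plane}

It remains to prove the obstruction used above.  It is part of the planar
classification in \cite{ct}.  As there, the tool is a height function in the
sense of Conway, Lagarias and Thurston \cite{cl,thurston}; see also
\cite{kenyon}.

A translation-invariant finitely dependent process is mixing under every
non-zero translation $\tau$.  Hence, if $\psi$ is a bounded measurable function
of the process,
\begin{equation}\label{eigen}
\psi\circ\tau=\alpha\psi\ \text{ a.s.\ with }\alpha\neq1
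\qquad\text{implies}\qquad\psi=0\ \text{ a.s.}
\end{equation}

\begin{prop}\label{obstruction}
Let $p,q\geq2$.  There is no translation-invariant finitely dependent tiling of
$\Z^2$ by a finite set of rectangles, each of which has width divisible by $p$
or height divisible by $q$.
\end{prop}

\begin{proof}
Suppose that there is such a tiling, and that it is $k$-dependent.  Regard sites
as unit squares with integer corners.  Let $H$ be the free product
$\langle a,b\mid a^p=b^q=1\rangle$.  Let $\mathcal T$ be its Bass--Serre tree,
whose vertices are the cosets $g\langle a\rangle$ and $g\langle b\rangle$, and
in which $g\langle a\rangle$ is joined to $g\langle b\rangle$ for each $g\in H$.

Reading $a$ for a step to the right and $b$ for a step upwards, the perimeter of
every tile spells the identity of $H$.  So there is an $H$-valued function
$\eta$ on the lattice points of the tile perimeters that is multiplied on the
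right by $a$ or $b$ under such steps.  It is unique up to left multiplication by
a constant.  For a site $v$, put $x(v):=\eta_v\langle b\rangle$, where $\eta_v$
is the value of $\eta$ at the lower left corner of the tile containing $v$.

The function $x$ is constant on tiles.  If $u$ and $v$ are neighbours then
$x(u)$ and $x(v)$ are at distance $0$ or $2$ in $\mathcal T$.  Indeed, if $v$
lies in the next tile to the right of $u$ then
$\eta_v\in\eta_u\langle a\rangle\langle b\rangle$, and if it lies in the next
tile above then $\eta_v\in\eta_u\langle b\rangle\langle a\rangle$.  Also, the
distance between $x(u)$ and $x(v)$ is determined by the tiles that meet any one
lattice path from $u$ to $v$.

Write $x_n:=x(n,0)$.  The distance from $x(0,k+1)$ to $x(n,k+1)$ is an
independent copy of $\dist(x_0,x_n)$, and the two differ by at most
$C:=4(k+1)$.  So the possible values of $\dist(x_0,x_n)$ lie in an interval of
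length $C$.  Let $\lambda_n$ be the least of them.  Then almost surely
\begin{equation}\label{lambda}
\lambda_n\leq\dist(x_r,x_{r+n})\leq\lambda_n+C\qquad\text{for all }r\in\Z,\ n\geq0.
\end{equation}

\emph{Step 1: if $\lambda_n$ is unbounded then $\lambda_n=\sigma n+O(1)$ for some
$\sigma>0$.}
Choose $n$ with $\ell:=\lambda_n/2-1-C>3C$.  The sequence $x_0,\ldots,x_n$ visits
every second vertex of the geodesic from $x_0$ to $x_n$, so some $x_i$ lies on
this geodesic within distance $1$ of its midpoint.  By \eqref{lambda},
\[
\lambda_i,\ \lambda_{n-i}\geq\ell
\qquad\text{and}\qquad
\lambda_i+\lambda_{n-i}\leq\lambda_n+C.
\]
Consider the points $x_0,x_i,x_n,x_{n+i},x_{2n},\ldots$.  The geodesics joining
consecutive points have length at least $\ell$.  By \eqref{lambda} again, two
successive geodesics overlap in length at most
$(\lambda_i+\lambda_{n-i}+2C-\lambda_n)/2\leq3C/2$.  Since $\mathcal T$ is a
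tree, it follows that $\dist(x_0,x_{rn})\geq2r(\ell-3C)$.  Hence
$\lambda_m\geq cm-C'$ for all $m$, with constants $c>0$ and $C'$.

Now let $0\leq l\leq m$, and let $y$ be the median of $x_0,x_l,x_m$.  There are
times $l'\leq l\leq m'$ at which $x_{l'}$ and $x_{m'}$ are within distance $1$ of
$y$.  The linear lower bound shows that $m'-l'$ is bounded by a constant, and
therefore so is $\dist(x_l,y)$.  Thus $\lambda_m=\lambda_l+\lambda_{m-l}+O(1)$.
This gives $\lambda_m=\sigma m+O(1)$ for some $\sigma\geq c$.

\emph{Step 2: $\lambda_n$ is bounded.}
Suppose not.  By Step 1, the random variable
\[
\chi:=\limsup_{m\to\infty}\bigl(\dist(x_0,x_m)-\sigma m\bigr)
\]
is finite.  The sequence $x_m$ has bounded steps and leaves every ball of the
tree, so $\dist(x_0,x_m)-\dist(x_1,x_m)$ is eventually constant, and it is even.
Translating the tiling one step to the left therefore changes $\chi$ by $\sigma$
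modulo $2$.  Applying \eqref{eigen} to $\exp(\pi\sqrt{-1}\,\chi)$ shows that
$\sigma$ is an even integer, so $\sigma\geq2$.  On the other hand, taking
expectations in \eqref{lambda} gives
\[
\sigma\leq2\,\P\bigl((0,0)\text{ and }(1,0)\text{ lie in different tiles}\bigr).
\]
So almost surely every tile has width $1$, and hence has height divisible by
$q$.  The lower ends of the tiles in a given column are then all congruent
modulo $q$.  Their common residue increases by $1$ under a vertical unit
translation, contradicting \eqref{eigen}.

\emph{Step 3: conclusion.}
The same arguments apply in the vertical direction.  So $x(\Z^2)$ is almost
surely a bounded subset of $\mathcal T$.  Its diameter is even, so it has a
unique circumcentre, which is a vertex.

Let $\rho=(\rho_1,\rho_2):H\to\Z/p\Z\times\Z/q\Z$ send $a$ to $(1,0)$ and $b$ to
$(0,1)$.  Normalize $\eta$ so that $\rho(\eta(z))\equiv z$ at every lattice point
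$z$ of the perimeters.  This determines $\eta$ up to left multiplication by an
element of $\ker\rho$.  If the circumcentre is $g\langle b\rangle$, then
$\rho_1(g)$ is a well-defined function of the tiling.  Translating the tiling
one step to the right replaces $\eta$ by $z\mapsto a\,\eta(z-(1,0))$, and so
increases $\rho_1(g)$ by $1$.  Apply \eqref{eigen} to the function that equals
$\exp(2\pi\sqrt{-1}\,\rho_1(g)/p)$ in this case and $0$ otherwise.  We conclude
that the circumcentre is almost surely not of the form $g\langle b\rangle$.
Using $\rho_2$ and a vertical translation, it is almost surely not of the form
$g\langle a\rangle$ either.  This is a contradiction.
\end{proof}

\section*{Open Questions}

\begin{enumerate}
\item What is the least $k$ for which $\Z^3$ has a translation-invariant
$k$-dependent perfect matching?  Is there an example with explicit cylinder
probabilities, like the colourings of \cite{hl}?
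\item Can the edge colouring in Theorem \ref{match} be made isometry-invariant,
or symmetric in the colours?  Our construction ties the colours on the
boundaries of the boxes to the coordinate directions.
\item Is the number $(m+1)^d+2$ optimal for translation-invariant finitely
dependent colourings that distinguish sites within $\infty$-distance $m$, when
$d\geq2$?
\item On a regular tree, is there a local constraint that has an
automorphism-invariant finitely dependent solution but no $O(\log^*n)$-round
algorithm?  The method of this article does not apply there, since
\eqref{count} fails.
\end{enumerate}

\end{document}
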